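# Szemerédi's theorem with $N^{1/2+o(1)}$ random differences, for progressions of every length

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$, we show that a random set of $N^{1/2+o(1)}$ integers in $[N]$ contains, with high probability, the common difference of a $k$-term progression in every dense subset of $[N]$. In all previous bounds the exponent tends to $1$ as $k\to\infty$. We also show that the random sequence containing $n$ with probability $n^{-b}$, where $b<1/2$, is almost surely good for multiple recurrence and multiple mean convergence of all orders. Both results follow from a new bound on the metric entropy of multiple correlation sequences.

## 1. Introduction

Throughout, $k=\ell+1\ge2$ is the length of the progressions, $[N]=\{1,\dots,N\}$, and $[N]_p$ contains each element of $[N]$ independently with probability $p$. How large must $p$ be so that, with high probability, every subset of $[N]$ of a given positive density contains a $k$-term progression with difference in $[N]_p$?

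### 1.1. Previous results

The following values of $p$ are known to suffice.

| Authors | Sufficient $p$ |
|---|---|
| Christ [5]; Frantzikinakis, Lesigne and Wierdl [8] | $N^{-1/2^{k-2}+o(1)}$ |
| Frantzikinakis, Lesigne and Wierdl [9] | $N^{-1/k+o(1)}$ |
| Briët, Dvir and Gopi [3]; Briët and Gopi [4] | $N^{-1/\lceil k/2\rceil+o(1)}$ |
| Briët and Castro-Silva [2], building on [1] | $N^{-2/k+o(1)}$ |
| Dahia [6] | $CN^{-c/\log\log k}$ |

The last two rows are the best previous bounds, with Dahia's the stronger for large $k$. In every row the exponent tends to $0$ as $k\to\infty$. The conjecture of [9], in its finite form, is that $pN/\log N\to\infty$ suffices.

### 1.2. New results

We obtain the exponent $1/2$ for every $k$.

**Theorem 1.** For every $k$ and $\alpha>0$ there is $C=C(k,\alpha)$ such that the following holds for all large $N$. If
$$p\ge N^{-1/2}\exp\big(C\sqrt{\log N}\big),$$
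then, with probability at least $1-e^{-\sqrt N}$, every $A\subseteq[N]$ with $|A|\ge\alpha N$ contains a $k$-term progression with difference in $[N]_p$.

The same statement in $\mathbb Z/N\mathbb Z$ follows at once. Section 7 treats vector spaces over a fixed prime field.

Theorem 1 improves the best known bound by a power of $N$ for every $k\ge5$. It gives no improvement for $k\le4$, and the conjecture remains open. Dahia's bound is governed by the size of an arithmetic Kakeya set, that is, a set containing a $k$-term progression with each difference in $[N]$. For $k\ge3$ such a set has at least $N^{6/11}$ elements, by Katz and Tao [15]. So no better Kakeya construction could give Theorem 1 by that argument.

The next theorem strengthens the intersectivity, averaging and pointwise averaging theorems of [9]. For $u_n=n^{-b}$, those theorems require $b<1/(\ell+1)$. A *system* is a probability space $(X,\mu)$ with a measure preserving map $T$, and $TF=F\circ T$.

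**Theorem 2.** Let $u_1\ge u_2\ge\cdots$ be probabilities with
$$\frac{\log(u_n\sqrt n)}{\sqrt{\log n}}\to\infty. \tag{1}$$
Let $U_n$ be independent $\{0,1\}$-valued variables with means $u_n$. Put $R=\{n:U_n=1\}=\{r_1<r_2<\cdots\}$ and $\sigma_N=\sum_{n\le N}u_n$. Almost surely, the following hold for all $\ell\ge1$ simultaneously.

**(a)** Every subset of $\mathbb N$ of positive upper density contains an $(\ell+1)$-term progression with difference in $R$.

**(b)** In every system and for all bounded $F_1,\dots,F_\ell$, the averages $\frac1N\sum_{n\le N}\prod_{j=1}^{\ell}T^{jr_n}F_j$ converge in $L^2$. Their limit equals that of $\frac1N\sum_{n\le N}\prod_{j=1}^\ell T^{jn}F_j$.

**(c)** If (1) holds with $\sqrt{\log n\log\log n}$ in the denominator, then in every system and for all bounded $F_1,\dots,F_\ell$,
$$\frac1{\sigma_N}\sum_{n\le N}(U_n-u_n)\prod_{j=1}^\ell T^{jn}F_j\to0\quad\text{almost everywhere.}$$

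In particular, all three conclusions hold for $u_n=n^{-b}$ with $0\le b<1/2$.

Let $\mathcal C_k(N)\subseteq[-1,1]^N$ be the set of all sequences
$$\xi(n)=\int F_0\cdot T^nF_1\cdots T^{\ell n}F_\ell\,d\mu\qquad(n\in[N]),$$
over all systems and all measurable $F_j:X\to[-1,1]$. The approach of [9] is to control the entropy of this class, which is done there with the exponent $1-1/k$. Our main estimate is the following.

**Theorem 3.** Let $N$ be large in terms of $k$, and let $1/N\le\varepsilon\le1/2$. Then $\mathcal C_k(N)$ can be covered by at most $e^K$ balls of radius $\varepsilon$ in the supremum norm, where
$$K=\sqrt N\,\exp\Big(C_k\sqrt{\log N\,\log(1/\varepsilon)}\Big).$$

### 1.3. Outline

By duality, it suffices to find a small family of tuples $(f_0,\dots,f_\ell)$ that contains, for every spread-out weight $w$, a near-maximizer of
$$\sum_{x,n}w(n)\prod_jf_j(x+jn).$$
We use three steps.

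1. After subtracting a small quadratic penalty, a maximizer satisfies a Lipschitz fixed-point equation. This expresses $f_j(x)$ through an average of the other functions along progressions through $x$.
2. By the large sieve, this average can be estimated using only differences in one residue class modulo a random prime $q\asymp\sqrt N$. So if the functions are known on $k-1$ terms of a progression of residue classes, they can be recovered on the remaining term.
3. Starting from only $N^{o(1)}$ classes, this rule reaches every class in $O_k(\sqrt{\log N})$ rounds. This is few enough to control the accumulated error.

Each class contains $O_k(\sqrt N)$ relevant points, so the maximizer has an approximate description of length $N^{1/2+o(1)}$.

The entropy framework and the use of residue classes come from [9]. The link with local decoding is due to [3]. Step 1 is related to the technique of replacing a function by a dual function, as used by Peluse and Prendiville [17]. Bounding the size of a locally correctable code through a small set that determines the other coordinates goes back to Katz and Trevisan [14]; see also the spanoids of [7]. The digit construction in Lemma 4 is the one used for Kakeya sets by Green and Ruzsa [12]. We twice use Maurey's method of sampling from a convex combination.

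Below, $N$ is large in terms of $k$, the indices $i,j$ range over $\{0,\dots,\ell\}$, and norms and inner products use counting measure unless a system is involved.

## 2. Propagation from a small set

A *configuration* is a tuple $\mathbf S=(S_0,\dots,S_\ell)$ of subsets of $\mathbb Z$. Inclusions, sums and dilations of configurations are taken componentwise. We identify a set $S$ with $(S,\dots,S)$. Define a new configuration $\Gamma\mathbf S$ by
$$(\Gamma\mathbf S)_j=\{y\in\mathbb Z:\ \text{there is }d\in\mathbb Z\text{ with }y+(i-j)d\in S_i\text{ for all }i\ne j\}.$$
We call $d$ a *witness*; the value $d=0$ is allowed.

The map $\Gamma$ is monotone. Witnesses can be added and multiplied by integers, so induction on $t$ gives
$$\Gamma^t\mathbf S+\Gamma^t\mathbf S'\subseteq\Gamma^t(\mathbf S+\mathbf S'),\qquad a\cdot\Gamma^t\mathbf S\subseteq\Gamma^t(a\cdot\mathbf S)\quad(a\in\mathbb Z). \tag{2}$$

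**Lemma 4.** For all integers $h,r\ge1$ there is $S\subseteq\mathbb Z$ with $|S|\le(5\ell^2)^r$ and
$$\Gamma^{3\ell^2h}S\supseteq\{0,1,\dots,2^{hr}-1\}.$$

*Proof.* Write $B(H)=[-H,H]\cap\mathbb Z$. Fix an integer $s\ge1$. For $t\ge0$ define $\mathbf P_t$ by
$$(\mathbf P_t)_j=B\big(s(\ell^2+j^2+t)\big).$$
We claim that $\mathbf P_{t+1}\subseteq\Gamma\mathbf P_t$. Let $y\in(\mathbf P_{t+1})_j$; by symmetry, assume $y\ge0$. If $y\le s\ell^2$, take $d=0$. Otherwise take $d=2sj$. For $i\ne j$ we then have
$$y+(i-j)d\ge s\ell^2-2s\ell^2=-s\ell^2$$
and
$$y+(i-j)d\le s\big(\ell^2+i^2+t+1-(i-j)^2\big)\le s(\ell^2+i^2+t).$$
This proves the claim.

Since $\mathbf P_0\subseteq B(2s\ell^2)$ and $\mathbf P_{3\ell^2}\supseteq B(4s\ell^2)$, we get
$$\Gamma^{3\ell^2}B(2s\ell^2)\supseteq B(4s\ell^2).$$
Applying this for $s=1,2,4,\dots,2^{h-1}$ shows that $\Gamma^{3\ell^2h}B(2\ell^2)\supseteq\{0,\dots,2^h-1\}$. Now take
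$$S=B(2\ell^2)+2^h\cdot B(2\ell^2)+\dots+2^{(r-1)h}\cdot B(2\ell^2).$$
Then $|S|\le(4\ell^2+1)^r$. The required inclusion follows from (2) and expansion in base $2^h$. ∎

## 3. Sampling in a residue class

For an integer $m\ge1$, let
$$W_m=\{w\in\mathbb R^N:\ \|w\|_1\le1,\ \|w\|_\infty\le1/m\}.$$
Let $V_m$ be the set of averages of $m$ vectors, each of which is zero or plus or minus a standard basis vector of $\mathbb R^N$. Then $|V_m|\le(2N+1)^m$, and $\|v\|_1\le1$ for $v\in V_m$.

Put $Q=\lceil\sqrt N\rceil$, and let $\mathcal P$ be the set of primes in $(Q,2Q]$. For $z\in\mathbb R^N$, $q\in\mathcal P$ and $c\in\mathbb Z/q\mathbb Z$, define
$$z^{q,c}(n)=q\,z(n)\,1_{n\equiv c\ (\mathrm{mod}\ q)},\qquad \nu_{z,q,c}=\frac{z^{q,c}}{\max(1,\|z^{q,c}\|_1)}.$$
Thus $\nu_{z,q,c}$ is supported on the class $c$ and has $\ell^1$ norm at most $1$.

**Lemma 5.** There is an absolute constant $C_0$ with the following property. Let $0<\eta\le1$, $m\ge C_0\eta^{-2}\sqrt N\log N$ and $w\in W_m$. Choose $q\in\mathcal P$ uniformly, and then $c\in\mathbb Z/q\mathbb Z$ uniformly. There is a random $v\in V_m$, independent of $(q,c)$, such that for every fixed $\beta\in[-1,1]^N$,
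$$\mathbb E\,|\langle\nu_{v,q,c}-w,\beta\rangle|\le\eta.$$

*Proof.* Write $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$ and $\hat z(\theta)=\sum_nz(n)e(n\theta)$. The large sieve inequality [16] states that
$$\sum_{q\le Y}\ \sum_{\substack{1\le a\le q\\(a,q)=1}}|\hat z(a/q)|^2\le(N+Y^2)\|z\|_2^2.$$
We have
$$\sum_nz^{q,c}(n)-\sum_nz(n)=\sum_{a=1}^{q-1}e(-ac/q)\,\hat z(a/q).$$
Orthogonality in $c$, the large sieve and the estimate $|\mathcal P|\gg Q/\log Q$ therefore give
$$\mathbb E_{q,c}\Big|\sum_nz^{q,c}(n)-\sum_nz(n)\Big|^2\le\frac{N+4Q^2}{|\mathcal P|}\|z\|_2^2\ll\sqrt N\log N\,\|z\|_2^2. \tag{3}$$

Consider the random vector that equals $\operatorname{sgn}w(n)$ times the $n$th basis vector with probability $|w(n)|$, and is zero with the remaining probability. Its mean is $w$. Let $v$ be the average of $m$ independent copies. Then
$$\mathbb E|\langle v-w,\beta\rangle|^2\le\frac1m,\qquad \mathbb E\|v\|_2^2\le\|w\|_2^2+\frac1m\le\frac2m. \tag{4}$$
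Since $\|\nu_{v,q,c}-v^{q,c}\|_1=\max(0,\|v^{q,c}\|_1-1)$ and $\|v\|_1\le1$, we have
$$|\langle\nu_{v,q,c}-w,\beta\rangle|\le\big|\|v^{q,c}\|_1-\|v\|_1\big|+|\langle v^{q,c}-v,\beta\rangle|+|\langle v-w,\beta\rangle|.$$
Conditionally on $v$, apply (3) to the first two terms, with $z=|v|$ and $z=v\beta$ respectively. By (4) and Cauchy–Schwarz, the expectation of the right side is $O\big((\sqrt N\log N/m)^{1/2}\big)$. This is at most $\eta$ if $C_0$ is large enough. ∎

## 4. A small family of near-maximizers

Let $M=kN$ and $I=\{0,\dots,M-1\}$. Let $\mathcal B$ be the compact set of tuples $f=(f_0,\dots,f_\ell)$ of functions $f_j:\mathbb Z\to[-1,1]$ that vanish outside $I$. Define
$$\phi_f(n)=\frac1M\sum_{x\in\mathbb Z}\prod_{j=0}^\ell f_j(x+jn)\qquad(n\in[N]).$$
Then $\|\phi_f\|_\infty\le1$. Telescoping the product gives
$$\|\phi_f-\phi_g\|_\infty\le\frac1M\sum_j\|f_j-g_j\|_1\qquad(f,g\in\mathcal B). \tag{5}$$

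**Proposition 6.** Let $N^{-2}\le\delta\le1/2$ and $L=\sqrt{\log N\log(1/\delta)}$. There are an integer $m\ge1$ and a finite family $\mathcal F\subseteq\mathcal B$ with
$$m+\log|\mathcal F|\le\sqrt N\,e^{O_k(L)}$$
such that every $w\in W_m$ satisfies
$$\max_{g\in\mathcal F}\langle w,\phi_g\rangle\ge\max_{f\in\mathcal B}\langle w,\phi_f\rangle-\delta.$$

*Proof.* Write $\operatorname{clip}(z)=\max(-1,\min(1,z))$. This function is $1$-Lipschitz.

**Step 1: parameters.** Put
$$h=\Big\lceil\sqrt{\log N/\log(1/\delta)}\Big\rceil,\qquad r=\Big\lceil\frac{\log_2(2Q)}h\Big\rceil,\qquad\tau=3\ell^2h,$$
$$\lambda=\frac\delta k,\qquad\eta=\frac{\delta}{4k}\Big(\frac\lambda k\Big)^{\tau},\qquad m=\big\lceil C_0\eta^{-2}\sqrt N\log N\big\rceil.$$
Take $S$ from Lemma 4, and write $S_{t,j}=(\Gamma^tS)_j$. Then $S_{0,j}=S$ and $S_{\tau,j}\supseteq\{0,\dots,2Q-1\}$.

The range of $\delta$ gives $\log(1/\delta)=O(L)$ and $\sqrt{\log N}=O(L)$. Hence $r=O(L)$ and $h\log(1/\delta)=O(L)$. It follows that
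$$\max\big(|S|,\ \eta^{-1},\ \delta^{-1},\ \log N\big)\le e^{O_k(L)}. \tag{6}$$

For each $0\le t<\tau$, each $j$ and each $y\in S_{t+1,j}$, fix a witness $d=d(t,j,y)$ once and for all. Thus
$$y_i:=y+(i-j)d\in S_{t,i}\qquad(i\ne j).$$

**Step 2: the family.** We define $\mathcal F$ as the set of outputs of a reconstruction procedure that does not depend on $w$. Its input has two parts.

- The first part consists of $v\in V_m$, $q\in\mathcal P$ and $a,b\in\mathbb Z/q\mathbb Z$. It determines the residue classes
$$Z(j,y)=\{x\in\mathbb Z:\ x\equiv y+a+jb\pmod q\}.$$
- The second part consists of a function $g_{0,j,y}:Z(j,y)\to\eta\mathbb Z\cap[-1,1]$, vanishing outside $I$, for each $j$ and each $y\in S$.

The labels $y$ are integers. Different labels may give the same class, and we do not require their functions to agree.

We define functions $g_{t,j,y}:Z(j,y)\to[-1,1]$, for $y\in S_{t,j}$, recursively in $t$. Let $y\in S_{t+1,j}$, take $d$ and $y_i$ from Step 1, and put $\nu=\nu_{v,q,d+b}$. If $x\in Z(j,y)$ and $n\equiv d+b\pmod q$, then
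$$x+(i-j)n\equiv y_i+a+ib\pmod q,$$
so $x+(i-j)n\in Z(i,y_i)$. We may therefore set
$$g_{t+1,j,y}(x)=1_I(x)\operatorname{clip}\Big(\frac1\lambda\sum_{n\in\operatorname{supp}\nu}\nu(n)\prod_{i\ne j}g_{t,i,y_i}\big(x+(i-j)n\big)\Big). \tag{7}$$
For each $j$, the classes $Z(j,y)$ with $0\le y<q$ partition $\mathbb Z$. The output $g\in\mathcal B$ is defined by $g_j=g_{\tau,j,y}$ on each of these classes.

Each class meets $I$ in at most $M/Q+1$ points. Counting inputs gives
$$\log|\mathcal F|\le m\log(2N+1)+3\log(2Q)+k|S|\Big(\frac MQ+1\Big)\log\frac3\eta.$$
By (6), this and $m$ are both at most $\sqrt N\,e^{O_k(L)}$.

**Step 3: a fixed-point equation.** Fix $w\in W_m$. Choose $f\in\mathcal B$ maximizing
$$\langle w,\phi_f\rangle-\frac\lambda{2M}\sum_j\|f_j\|_2^2.$$
The subtracted term lies between $0$ and $k\lambda/2=\delta/2$, so
$$\langle w,\phi_f\rangle\ge\max_{f'\in\mathcal B}\langle w,\phi_{f'}\rangle-\delta/2. \tag{8}$$
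Put
$$\beta_{j,x}(n)=\prod_{i\ne j}f_i\big(x+(i-j)n\big).$$
This does not involve $f_j$. Fix $j$ and $x\in I$. As a function of the single value $z=f_j(x)\in[-1,1]$, the objective is a constant plus
$$\frac1M\Big(z\langle w,\beta_{j,x}\rangle-\frac\lambda2z^2\Big).$$
Maximality therefore gives
$$f_j(x)=\operatorname{clip}\big(\lambda^{-1}\langle w,\beta_{j,x}\rangle\big)\qquad(x\in I). \tag{9}$$

**Step 4: reconstructing $f$.** Keep $w$ and $f$ fixed, and choose the input at random. Take $v$ as in Lemma 5. Independently of $v$, choose $q\in\mathcal P$ uniformly, and then choose $a,b$ independently and uniformly modulo $q$. Let $g_{0,j,y}$ be the restriction of $f_j$ to $Z(j,y)$, rounded towards zero to a multiple of $\eta$. Define
$$\operatorname{Err}(t,j,y)=\frac qM\sum_{x\in Z(j,y)}|g_{t,j,y}(x)-f_j(x)|,\qquad E_t=\sup_{j,\ y\in S_{t,j}}\mathbb E\operatorname{Err}(t,j,y).$$

Given $(v,q,b)$, each $Z(j,y)$ is a uniformly random class modulo $q$. So for any $\psi:I\to\mathbb R$ that does not depend on $a$,
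$$\mathbb E_a\,\frac qM\sum_{x\in Z(j,y)\cap I}\psi(x)=\frac1M\sum_{x\in I}\psi(x). \tag{10}$$
In particular, $E_0\le\eta$.

Let $y\in S_{t+1,j}$, with $d$, $y_i$ and $\nu$ as in Step 2. Compare (7) with (9) and telescope the product. For $x\in Z(j,y)\cap I$ this gives
$$\lambda|g_{t+1,j,y}(x)-f_j(x)|\le|\langle\nu-w,\beta_{j,x}\rangle|+\sum_{n\in\operatorname{supp}\nu}|\nu(n)|\sum_{i\ne j}\big|(g_{t,i,y_i}-f_i)\big(x+(i-j)n\big)\big|.$$
For $x\notin I$ the left side is zero. For each $n\in\operatorname{supp}\nu$, translation by $(i-j)n$ maps $Z(j,y)$ bijectively onto $Z(i,y_i)$. Summing over $x$ and using $\|\nu\|_1\le1$, we obtain, for every outcome,
$$\lambda\operatorname{Err}(t+1,j,y)\le\frac qM\sum_{x\in Z(j,y)\cap I}|\langle\nu-w,\beta_{j,x}\rangle|+\sum_{i\ne j}\operatorname{Err}(t,i,y_i). \tag{11}$$

The vector $\nu=\nu_{v,q,d+b}$ does not depend on $a$. By (10), the first term on the right of (11) has expectation
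$$\frac1M\sum_{x\in I}\mathbb E\,|\langle\nu_{v,q,d+b}-w,\beta_{j,x}\rangle|.$$
Here $d$ and $\beta_{j,x}$ are deterministic, and $d+b$ is uniform modulo $q$ given $(v,q)$. By Lemma 5, this expectation is at most $\eta$.

The labels $y_i$ are also deterministic, so taking expectations in (11) gives
$$\lambda E_{t+1}\le\eta+\ell E_t.$$
This uses no independence between rounds. By induction, $E_t\le(k/\lambda)^t\eta$, and hence $E_\tau\le\delta/(4k)$.

Finally, the output $g$ satisfies
$$\frac1M\|g_j-f_j\|_1=\frac1q\sum_{0\le y<q}\operatorname{Err}(\tau,j,y)\le\frac1Q\sum_{0\le y<2Q}\operatorname{Err}(\tau,j,y).$$
By (5), $\mathbb E\|\phi_g-\phi_f\|_\infty\le2kE_\tau\le\delta/2$. So some $g\in\mathcal F$ has $\|\phi_g-\phi_f\|_\infty\le\delta/2$. Together with (8) and $\|w\|_1\le1$, this proves the proposition. ∎

## 5. Proof of Theorem 3

Let $\mathcal K$ be the convex hull of $\{\phi_f:f\in\mathcal B\}$. It is a compact subset of $[-1,1]^N$.

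We first show that $\mathcal C_k(N)\subseteq k\cdot\mathcal K$. Let $\xi\in\mathcal C_k(N)$ be given by $F_0,\dots,F_\ell$. For $\omega\in X$, set $f_0^\omega(x)=F_0(T^x\omega)$ for $0\le x<N$. For $j\ge1$, set $f_j^\omega(x)=F_j(T^x\omega)$ for $x\in I$. Extend these functions by zero. If $0\le x<N$ and $n\in[N]$, then $x+jn\in I$ for all $j$. Invariance of $\mu$ therefore gives
$$\int\phi_{f^\omega}(n)\,d\mu(\omega)=\frac NM\,\xi(n)=\frac{\xi(n)}k.$$
Thus $\xi/k\in\mathcal K$.

Put $\delta=\varepsilon/(2k)$, which is at least $N^{-2}$ for large $N$. It suffices to cover $\mathcal K$ by balls of radius $2\delta$. Take $m$ and $\mathcal F$ from Proposition 6, and let $\mathcal K_0$ be the convex hull of $\{\phi_g:g\in\mathcal F\}$.

Let $\phi\in\mathcal K$. Proposition 6 gives
$$\max_{w\in W_m}\ \min_{\psi\in\mathcal K_0}\langle w,\phi-\psi\rangle\le\delta.$$
Both sets are compact and convex. By the minimax theorem, a single $\psi\in\mathcal K_0$ satisfies $\langle w,\phi-\psi\rangle\le\delta$ for all $w\in W_m$. Consequently, the set
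$$H=\{n\in[N]:|\phi(n)-\psi(n)|>\delta\}$$
has fewer than $m$ elements. Otherwise, taking $w=m^{-1}\operatorname{sgn}(\phi-\psi)$ on $m$ points of $H$, and zero elsewhere, would give a contradiction.

Write $\psi$ as the mean of a random $\phi_g$ with $g\in\mathcal F$. Let $\psi'$ be the average of $s=\lceil2\delta^{-2}\log(4N)\rceil$ independent samples. By Hoeffding's inequality,
$$\mathbb P\big(\|\psi'-\psi\|_\infty>\delta\big)\le2Ne^{-s\delta^2/2}\le\tfrac12.$$
Fix an outcome with $\|\psi'-\psi\|_\infty\le\delta$. For each $n\in H$, replace $\psi'(n)$ by an element of $\delta\mathbb Z\cap[-1,1]$ within $\delta$ of $\phi(n)$. The resulting vector is within $2\delta$ of $\phi$.

At most $|\mathcal F|^s(1+3N/\delta)^m$ vectors arise in this way. By Proposition 6 and (6), the logarithm of this number is at most $\sqrt N\,e^{O_k(L)}$. Since $\log(1/\delta)=O_k(\log(1/\varepsilon))$, the theorem follows. ∎

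## 6. Random differences

Let $U_1,\dots,U_N$ be independent $\{0,1\}$-valued variables with means $u_n$, and let $\sigma_N=\sum_{n\le N}u_n$. Put
$$\Delta_k(N)=\sup_{\xi\in\mathcal C_k(N)}\frac1{\sigma_N}\Big|\sum_{n\le N}(U_n-u_n)\xi(n)\Big|.$$

**Proposition 7.** There is $C_k'$ such that the following holds for $N$ large in terms of $k$. If $6/N\le\varepsilon\le1/2$ and
$$\sigma_N\ge\sqrt N\exp\Big(C_k'\sqrt{\log N\log(1/\varepsilon)}\Big),$$
then $\mathbb P(\Delta_k(N)>\varepsilon)\le e^{-\sqrt N}$.

*Proof.* Take the centres of a cover from Theorem 3 with radius $\varepsilon/6$. By truncation, we may assume they lie in $[-1,1]^N$. Add the all-ones vector to this list. For each listed vector $\psi$, Bernstein's inequality gives
$$\mathbb P\Big(\Big|\sum_n(U_n-u_n)\psi(n)\Big|>\frac{\varepsilon\sigma_N}2\Big)\le2\exp(-\varepsilon^2\sigma_N/10).$$
We have $\log(1/\varepsilon)\le\sqrt{\log N\log(1/\varepsilon)}$. So for large $C_k'$, the union of these events has probability at most $e^{-\sqrt N}$.

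Outside this union, the all-ones vector gives $\sum_nU_n\le2\sigma_N$, and hence $\sum_n|U_n-u_n|\le3\sigma_N$. Approximating each $\xi$ by a centre gives $\Delta_k(N)\le\varepsilon/2+3\varepsilon/6=\varepsilon$. ∎

### Proof of Theorem 1

For $A\subseteq[N]$, let $\xi_A(n)$ be the number of $k$-term progressions in $A$ with difference $n$, divided by $2N$. Then $\xi_A\in\mathcal C_k(N)$: use the shift on $\mathbb Z/2N\mathbb Z$ and $F_j=1_A$. There is no wrap-around, since $x+n\le2N$ for $x\in A$ and $n\in[N]$.

By Szemerédi's theorem [18] and Varnavides's averaging argument [19], there is $\gamma=\gamma(k,\alpha)\in(0,1)$ such that $\sum_n\xi_A(n)\ge\gamma N$ whenever $|A|\ge\alpha N$ and $N$ is large. Apply Proposition 7 with $u_n=p$ and $\varepsilon=\gamma/2$. With probability at least $1-e^{-\sqrt N}$, every such $A$ satisfies
$$\sum_nU_n\xi_A(n)\ge\gamma pN/2>0.\qquad∎$$

### Proof of Theorem 2

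Monotonicity gives $\sigma_N\ge Nu_N$. By (1), Proposition 7 applies for each fixed $k$ and $\varepsilon$ once $N$ is large. By the Borel–Cantelli lemma, almost surely
$$\Delta_k(N)\to0\quad\text{for every }k.$$
Fix such an outcome. Taking $\xi=1$ gives $|R\cap[N]|/\sigma_N\to1$.

For any sequence $(G_n)$, write $\bar G_n=\frac1n(G_1+\dots+G_n)$. Summation by parts gives
$$\frac1{\sigma_N}\sum_{n\le N}u_nG_n=\sum_{n<N}\frac{n(u_n-u_{n+1})}{\sigma_N}\bar G_n+\frac{Nu_N}{\sigma_N}\bar G_N. \tag{12}$$
This is a convex combination in which the weight of each fixed $\bar G_n$ tends to zero. So the left side inherits any norm limit of $\bar G_n$. For real sequences, its lower limit is at least $\liminf\bar G_n$.

**(a)** Let $A$ have positive upper density. Furstenberg's correspondence principle and multiple recurrence theorem [10] give a system and a measurable set $E$ such that $\xi(n)=\mu\big(\bigcap_jT^{-jn}E\big)$ satisfies
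$$\bar d\Big(\bigcap_j(A-jn)\Big)\ge\xi(n)\ \text{ for all }n,\qquad\liminf_N\frac1N\sum_{n\le N}\xi(n)>0.$$
By (12) and $\Delta_k(N)\to0$, we have $\liminf_N\sigma_N^{-1}\sum_{n\le N}U_n\xi(n)>0$. Thus $\xi(n)>0$ for some $n\in R$.

**(b)** By multilinearity, assume the $F_j$ take values in $[-1,1]$. Put
$$G_n=\prod_{j=1}^\ell T^{jn}F_j,\qquad D_N=\frac1{\sigma_N}\sum_{n\le N}(U_n-u_n)G_n.$$
Taking $F_0=\operatorname{sgn}D_N$ shows that
$$\|D_N\|_{L^1(\mu)}\le\Delta_k(N). \tag{13}$$
By the theorem of Host and Kra [13], $\bar G_N$ converges in $L^2$. (The non-invertible case follows by passing to the natural extension.) By (12), (13) and $|R\cap[N]|\sim\sigma_N$, the averages of $G_n$ along $R$ converge in $L^1$ to the same limit. They are bounded by $1$, so they also converge in $L^2$.

**(c)** Under the stronger hypothesis, Proposition 7 applies with $\varepsilon=(\log N)^{-2}$. So we may also assume that, for every $k$, $\Delta_k(N)\le(\log N)^{-2}$ for all large $N$.

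Let $N_s=\lceil\exp(s^{2/3})\rceil$. By (13), $\sum_s\|D_{N_s}\|_{L^1(\mu)}<\infty$, so $D_{N_s}\to0$ almost everywhere. Since $\sigma_N/N$ is non-increasing,
$$1\le\sigma_{N_{s+1}}/\sigma_{N_s}\le N_{s+1}/N_s\to1.$$
Together with $|R\cap[N]|\sim\sigma_N$, this gives $\sum_{N_s<n\le N_{s+1}}(U_n+u_n)=o(\sigma_{N_s})$. Hence $|D_N|\le|D_{N_s}|+o(1)$ uniformly for $N_s\le N\le N_{s+1}$, and (c) follows. ∎

## 7. Vector spaces

Briët and Castro-Silva [2] also proved their bound $p\ge N^{-2/k+o(1)}$ in vector spaces. Our argument improves that case too for $k\ge5$.

**Theorem 8.** Fix $k$, a field $\mathbb F$ of prime order at least $k$, and $\alpha,\kappa>0$. Let $G=\mathbb F^D$, $N=|G|$ and $p\ge N^{-1/2+\kappa}$, and let $R$ be a $p$-random subset of $G$. With probability tending to $1$ as $D\to\infty$, every $A\subseteq G$ with $|A|\ge\alpha N$ contains a $k$-term progression with difference in $R\setminus\{0\}$.

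*Proof.* We first prove replacements for Lemma 4 and inequality (3).

*Propagation.* Let $J\subseteq\{0,\dots,\ell\}$ with $|J|\ge2$. Consider the following process on $J\times\mathbb F^r$: if all but one of the points $(j,x+jd)$, $j\in J$, are known, then the last becomes known. Let $s(n,r)$ be the least number such that, for every $J$ of size $n$, some initial set of at most that size makes all points known. Then $s(2,r)=1$ and $s(n,0)\le n$. We claim that, for $n\ge3$ and $r\ge1$,
$$s(n,r)\le s(n,r-1)+n|\mathbb F|\,s(n-1,r-1).$$

To see this, first make $J\times V$ known for a hyperplane $V$. Fix $i\in J$ and a nonzero coset $z+V$. The progressions
$$\big(j,\ (j-i)z+x+jd\big)_{j\in J}\qquad(x,d\in V)$$
have known $i$th term. They therefore give a copy of the process on $(J\setminus\{i\})\times V$. Thus $s(n-1,r-1)$ further points make $\{j\}\times((j-i)z+V)$ known for all $j\in J\setminus\{i\}$. Ranging over $i$ and the cosets proves the claim. Hence $s(k,r)=O_{k,\mathbb F}(r^{k-2})$.

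Fix $r$ with $s(k,r)\le|\mathbb F|^{\kappa r/2}$. Let $S'$ be the projection to $\mathbb F^r$ of an optimal initial set for $J=\{0,\dots,\ell\}$. Define $\Gamma$ as in Section 2, with witnesses in the vector space. The configurations $\Gamma^tS'$ increase, since $S'\subseteq\Gamma S'$. They stabilize within $\tau=k|\mathbb F|^r$ steps at a configuration closed under the process. So $\Gamma^\tau S'=\mathbb F^r$.

Let $B$ and $S$ be the Cartesian powers of $\mathbb F^r$ and $S'$ with exponent $\lfloor D/(2r)\rfloor$. Choosing witnesses in each factor gives $\Gamma^\tau S=B$. Moreover, $q:=|B|\asymp\sqrt N$ and $|S|\le N^{\kappa/4}$.

*Sampling.* Let $\pi:G\to B$ be a uniformly random linear surjection, and let $c\in B$ be uniform and independent of $\pi$. For $n\ne0$, we have $\theta:=\mathbb P(\pi(n)=0)=(N/q-1)/(N-1)\le1/q$. For $z:G\to\mathbb R$, the variable $q\sum_{\pi(n)=c}z(n)$ has mean $\sum_nz(n)$ and variance
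$$q(1-\theta)\|z\|_2^2+(q\theta-1)\Big(\sum_nz(n)\Big)^2\le\sqrt N\,\|z\|_2^2.$$
This replaces (3), so Lemma 5 holds with fibres of $\pi$ in place of residue classes.

*Conclusion.* In Section 4, let both $x$ and $n$ range over $G$, and take $I=G$ and $M=N$. Use the $S$ and $\tau$ just constructed. Replace the random prime by $\pi$, take $a,b\in B$, and put $Z(j,y)=\pi^{-1}(y+a+jb)$. Steps 2–4 apply as written, except that the final error sum is exactly $q^{-1}\sum_{y\in B}\operatorname{Err}(\tau,j,y)$. For fixed $\delta$, the parameter $\eta$ is a constant, and there are at most $N^D$ choices of $\pi$. Hence $m+\log|\mathcal F|=O(N^{1/2+\kappa/4})$.

The minimax argument of Section 5 now covers $\{\phi_f\}$ by $\exp(O(N^{1/2+\kappa/4}\log N))$ balls of radius $2\delta$. Since $pN\ge N^{1/2+\kappa}$, the union bound in Proposition 7 shows that
$$\sup_f\frac1{pN}\Big|\sum_{n\in G}(1_R(n)-p)\phi_f(n)\Big|\to0\quad\text{in probability.}$$
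By Szemerédi's theorem for vector spaces [11] and averaging, there is $\gamma=\gamma(k,\mathbb F,\alpha)>0$ such that $\sum_n\phi_f(n)\ge\gamma N$ whenever $f=(1_A,\dots,1_A)$ with $|A|\ge\alpha N$. So with high probability, every such $f$ satisfies $\sum_{n\in R}\phi_f(n)\ge\gamma pN/2>1$. The term $n=0$ contributes at most $1$, and the theorem follows. ∎
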